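\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HG}{H\backslash G}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Limiting distribution of every lattice orbit]{The limiting distribution of every lattice orbit on a homogeneous variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a connected linear Lie group $G$, ordered by a matrix norm, and let $H$ be an algebraic subgroup of $G$. Gorodnik and Weiss determined the distribution of the dense $\Gamma$-orbits in $\HG$ when $H$ is semisimple and balanced. We consider all algebraic $H$ and all orbits. We give a condition on $H$ under which every orbit of every lattice has a limiting distribution, and we describe the limit. The condition holds for all groups without real characters and for parabolic subgroups. It is optimal: when it fails, the topologically generic orbit of $\SL(d,\Z)$ has no limiting distribution. The limit for a dense orbit can have both a singular and an absolutely continuous part.
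\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be a closed connected subgroup of $\SL(d,\R)$ with a lattice $\Gamma$ and a Haar measure $m$ of covolume one. Let $H\subset G$ be the identity component of a real algebraic group. We assume that $H$ is noncompact, and denote by $\lambda$ a left Haar measure on it. Fix a norm on $\Mat_d(\R)$ and put $L_T=\{g\in L:\|g\|<T\}$ for $L\subset G$. For $x\in\HG$ and $\varphi\in C_c(\HG)$, we are interested in the behavior as $T\to\infty$ of
$$
S_{\varphi,x}(T)=\sum_{\gamma\in\Gamma_T}\varphi(x\gamma),
\quad\text{compared with}\quad
\widetilde S_{\varphi,x}(T)=\int_{G_T}\varphi(xg)\,dm(g).
$$

\subsection{A simple case}
Take $G=\SL(2,\R)$ and $\Gamma=\SL(2,\Z)$. If $H$ is unipotent, then $\HG$ is the punctured plane. Ledrappier \cite{L} and Nogueira \cite{N} showed that for a dense orbit, $S_{\varphi,x}(T)/T$ converges to the integral of $\varphi$ against a density. For a discrete orbit the same quantity converges as well, but the limit is an atomic measure. If instead $H$ is the diagonal group, the problem concerns the geodesic flow, whose dense orbits need not have a distribution at all. Our purpose is to locate the boundary between these two kinds of behavior.

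\subsection{The general problem}
After work of Gorodnik on boundaries and spaces of frames \cite{G1,G2}, Gorodnik and Weiss \cite[Cor.~2.12]{GW} proved that $S_{\varphi,x}\sim\widetilde S_{\varphi,x}$, and identified the limiting density, under three hypotheses: $H$ is semisimple, $H$ is \emph{balanced} (no simple factor stays bounded on a positive proportion of $H_T$), and $x\Gamma$ is dense.

The closest later result is due to Guilloux \cite{Gu}, who works in an $S$-arithmetic setting. He allows $H$ to be a semidirect product of a semisimple and a unipotent group. He assumes that $G$ is reductive, that $\Gamma$ is arithmetic, that the norm is an $\ell^p$-norm which is monotone in the two parts of $H$, and that every \emph{dominant} normal subgroup of $H$ has a dense orbit. Gorodnik and Nevo \cite{GN} treat general algebraic $H$ for almost every $x$. Certain bundles over Grassmannians, which lie outside our setting, are studied in \cite{BX,BS}.

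For an $H$-invariant subspace $W\subset\R^d$ let $\chi_W(h)=\det(h|_W)$. We call $H$ \emph{tame} if for every such $W$,
\begin{equation}\label{tame}
\lim_{R\to\infty}\ \limsup_{T\to\infty}\ \frac{\lambda(\{h\in H_T:\chi_W(h)>R\})}{\lambda(H_T)}=0.
\end{equation}
This condition involves neither $\Gamma$ nor $x$, and we will see that it does not depend on the norm.

\begin{thm}\label{main}
\begin{itemize}
\item[(i)] Suppose $H$ is tame. Then for every $x\in\HG$ there is a Radon measure $\mu_x$, whose support is $\overline{x\Gamma}$, such that
$$
\frac{S_{\varphi,x}(T)}{\lambda(H_T)}\longrightarrow\int_{\HG}\varphi\,d\mu_x\qquad\text{for all }\varphi\in C_c(\HG).
$$
\item[(ii)] Suppose $H$ is not tame, $G=\SL(d,\R)$ and $\Gamma=\SL(d,\Z)$. Let $\varphi\in C_c(\HG)$ be non-negative and nonzero. Then there is a residual set of points $x$ with dense orbit for which $S_{\varphi,x}(T)/\lambda(H_T)$ does not converge.
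\end{itemize}
\end{thm}

Thus tameness is necessary and sufficient for all orbits of all lattices to have a limiting distribution. Theorem \ref{formula} gives a formula for $\mu_x$. Corollary \ref{criterion} gives a sufficient condition for $S_{\varphi,x}\sim\widetilde S_{\varphi,x}$, which is also necessary for irreducible lattices in semisimple groups.

Part (ii) cannot hold for every pair $(G,\Gamma)$, as one sees by taking $G=H$ to be a diagonal group. We do not obtain rates of convergence, and we do not consider the symmetric space distance functions of \cite{GW}.

\subsection{Applications}
\begin{cor}\label{app1}
The conclusion of Theorem \ref{main}(i) holds in the following cases.
\begin{itemize}
\item[(a)] $H$ is generated by unipotent and compact subgroups. In particular, $H$ may be any semisimple group, balanced or not.
\item[(b)] $G$ is semisimple and $H$ is the identity component of a parabolic subgroup.
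\end{itemize}
\end{cor}

In case (a), Corollary \ref{criterion} also removes, over $\R$, the assumptions on $G$, $\Gamma$ and the norm from Guilloux's theorem. When his density hypothesis fails, limits of a different kind appear.

\begin{cor}\label{app2}
There are a unipotent subgroup $H\cong\R^4$ of $G=\SL(10,\R)$ and a dense $\SL(10,\Z)$-orbit in $\HG$ whose limiting distribution has a nonzero absolutely continuous part and a nonzero singular part.
\end{cor}

As in \cite{GW}, we pass by duality to averages over balls in $H$ acting on $G/\Gamma$. Resolution of singularities was used to compute the volumes of such balls in \cite{BO,CT}; see \cite{M} for the semisimple case. We use it to sweep out almost all of $H_T$ by a fixed family of curves. After a small perturbation, these curves satisfy the hypothesis of an equidistribution theorem of Bersudsky, Shah and Xing \cite{BSX}, which rests on Ratner's theorems and is our main dynamical input. A related passage between expanding translates and single curves appears in \cite{SY}.

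\section{Notation and Statement of Results}
\subsection{The general setup}
We prove everything, including Theorem \ref{main}, for a wider class of balls. Let $\Psi:G\to\GL(n,\R)$ be a continuous representation and let $\|\cdot\|$ be a norm on $\Mat_n(\R)$. Assume that $D(g)=\|\Psi(g)\|$ is proper, and put $L_T=\{g\in L:D(g)<T\}$. We assume that $H$ is noncompact and that the graph of $\Psi|_H$ is the identity component of a real algebraic subgroup of $\SL(d,\R)\times\GL(n,\R)$. The last assumption is automatic for connected semisimple $H$. Stabilizers with finitely many components are handled by lifting $\varphi$ to the finite cover $H^\circ\backslash G$.

Let $\pi:G\to G/\Gamma$ and $\tau:G\to\HG$ be the projections, and let $m'$ be the invariant probability measure on $G/\Gamma$. The skew balls
$$
H_T[g_1,g_2]=\{h\in H:D(g_1hg_2)<T\}
$$
are the balls for the norm $A\mapsto\|\Psi(g_1)A\Psi(g_2)\|$. For $f\in C_c(G)$ put
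$$
f^H(\tau(g))=\int_Hf(h^{-1}g)\,d\lambda(h),\qquad f^\Gamma(\pi(g))=\sum_{\gamma\in\Gamma}f(g\gamma).
$$
Every non-negative $\varphi\in C_c(\HG)$ equals $f^H$ for some $f\ge0$. A measure $\rho$ on $G/\Gamma$ lifts to a measure $\widetilde\rho$ on $G$, defined by $\widetilde\rho(f)=\rho(f^\Gamma)$.

A \emph{u-subgroup} is a subgroup generated by unipotent one-parameter subgroups. If $F\subset G$ is a u-subgroup and $q\in G/\Gamma$, then by Ratner's theorem \cite{R}, $\overline{Fq}=Lq$ for a closed connected group $L\supset F$. This orbit carries an $L$-invariant probability measure, which we denote by $m_{F,q}$.

\subsection{Averages over $H$}
\begin{thm}\label{averages}
Suppose $H$ is tame. Then there exist
\begin{itemize}
\item a function $\Lambda(T)=T^a(\log T)^b$, with $a>0$ and $b\in\Z_{\ge0}$,
\item nontrivial u-subgroups $F_1,\dots,F_k$ of $G$, normalized by $H$,
\item nonzero finite measures $\sigma_1,\dots,\sigma_k$ on $H\times\mathcal K$, where $\mathcal K$ is a compact subset of $\Mat_n(\R)\smallsetminus\{0\}$,
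\end{itemize}
all independent of the norm and of $\Gamma$, with the following properties. First,
\begin{equation}\label{volume}
\frac{\lambda(H_T)}{\Lambda(T)}\longrightarrow\sum_{j=1}^k\int\frac{d\sigma_j(h,M)}{\|M\|^a}.
\end{equation}
Second, for every $q\in G/\Gamma$ and $\psi\in C_c(G/\Gamma)$,
\begin{equation}\label{Hlimit}
\frac1{\Lambda(T)}\int_{H_T}\psi(h^{-1}q)\,d\lambda(h)\longrightarrow
\sum_{j=1}^k\int\frac{(h\,m_{F_j,q})(\psi)}{\|M\|^a}\,d\sigma_j(h,M).
\end{equation}
\end{thm}

\subsection{The limiting measure}
\begin{thm}\label{formula}
Suppose $H$ is tame. Let $g_0\in G$, $x=\tau(g_0)$, $q=\pi(g_0)$, and let $\varphi=f^H$ with $f\in C_c(G)$. Then
\begin{equation}\label{Slimit}
\frac{S_{\varphi,x}(T)}{\Lambda(T)}\longrightarrow
\sum_{j=1}^k\int\!\!\int_G\frac{f(g)\,d(h\,\widetilde m_{F_j,q})(g)}{\|\Psi(g_0)^{-1}M\Psi(g)\|^a}\,d\sigma_j(h,M).
\end{equation}
The same formula holds for $\widetilde S_{\varphi,x}$, with each measure $h\,\widetilde m_{F_j,q}$ replaced by $m$.
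\end{thm}

\subsection{Dominant subgroups}
The groups $F_j$ can be recognized from volume growth alone. Adapting a term from \cite{Gu}, we call a u-subgroup $F\subset G$ \emph{dominant} if it is normalized by $H$ and $\lambda(H_T\cap FC)/\lambda(H_T)\not\to0$ for some compact $C\subset H$.

\begin{prop}\label{dominant}
Suppose $H$ is tame. Let $\mathcal F$ be a finite family of u-subgroups of $G$ normalized by $H$. Then
$$
\sup_C\ \limsup_{T\to\infty}\frac{\lambda\left(H_T\cap\bigcup_{F\in\mathcal F}FC\right)}{\Lambda(T)}=\sum_j\int\frac{d\sigma_j}{\|M\|^a},
$$
where $C$ runs over the compact subsets of $H$, and $j$ runs over the indices for which $F_j$ lies in a member of $\mathcal F$. In particular, a u-subgroup normalized by $H$ is dominant if and only if it contains some $F_j$.
\end{prop}

\begin{cor}\label{criterion}
Suppose $H$ is tame, and let $x=\tau(g_0)$, $q=\pi(g_0)$.
\begin{itemize}
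\item[(i)] If $\overline{Fq}=G/\Gamma$ for every dominant $F$, then $S_{\varphi,x}(T)\sim\widetilde S_{\varphi,x}(T)$ for all nonzero $\varphi\ge0$ in $C_c(\HG)$.
\item[(ii)] Let $G$ be semisimple without compact factors and let $\Gamma$ be irreducible. Then $\mu_x$ has a nonzero absolutely continuous part if and only if some $F_jq$ is dense. It has a nonzero singular part if and only if some $F_jq$ is not dense. In particular, the converse of {\rm (i)} holds.
\end{itemize}
\end{cor}

\section{Basics}
For a subspace $W\subset\R^d$ let $p_W\in\bigwedge\R^d$ be the exterior product of a basis of $W$, with $p_{\{0\}}=1$. The word \emph{definable} refers to the real field with restricted analytic functions and all real power functions. This structure is o-minimal and polynomially bounded \cite{Mi}. The next statement collects results of \cite[\S\S1--2]{BSX}.

\begin{thm}[Bersudsky, Shah, Xing]\label{bsx}
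Let $c:[t_0,\infty)\to G$ be continuous and definable. Suppose $c$ is \emph{non-contracting}, meaning that $c(t)p_W\not\to0$ for every subspace $W\subset\R^d$. Then there are a u-subgroup $F\subset G$, called the \emph{hull} of $c$, and an element $g\in G$, such that:
\begin{itemize}
\item[(a)] $c(t)F\to gF$ in $G/F$;
\item[(b)] for a vector $v$ in a rational representation of $\SL(d,\R)$, the curve $c(t)v$ is bounded if and only if $F$ fixes $v$;
\item[(c)] for all $q\in G/\Gamma$ and $\psi\in C_c(G/\Gamma)$,
$$\frac1T\int_{t_0}^T\psi(c(t)q)\,dt\longrightarrow(g\,m_{F,q})(\psi).$$
\end{itemize}
\end{thm}

We will use (b) in a single representation, supplied by a uniform version of Chevalley's theorem.

\begin{lemma}\label{chevalley}
There is a rational representation $V_0$ of $\SL(d,\R)$ such that every u-subgroup is the identity component of the stabilizer of a vector in $V_0$.
\end{lemma}

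\begin{proof}
A u-subgroup $F$ is the identity component of the real points of its Zariski closure $\mathbf F$ \cite[Lemma 2.9]{S}. The nilpotent elements of its Lie algebra span an ideal containing the generators of $F$, so this Lie algebra has a basis of nilpotent elements $Y_i$. Hence $\mathbf F$ is the closure of the image of $(s_i)\mapsto\prod\exp(s_iY_i)$, a polynomial map of degree at most $d^3$ in at most $d^2$ variables. By B\'ezout's inequality, $\deg\mathbf F\le\ell$, where $\ell$ depends only on $d$.

Let $\mathcal P$ be the space of polynomials of degree at most $\ell$ on $\Mat_d(\R)$, with the action by right translation. Let $\mathcal I\subset\mathcal P$ consist of the polynomials vanishing on $\mathbf F$. The common zero set of $\mathcal I$ is $\mathbf F$ \cite{He}, so the stabilizer of $\mathcal I$ is $\mathbf F(\R)$. Unipotent elements have determinant one on $\mathcal I$, so $F$ fixes the top exterior power of $\mathcal I$. We may take $V_0=\bigwedge\mathcal P$.
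\end{proof}

\section{Norm balls as families of curves}\label{curves}
In this section $H$ is not assumed to be tame. We use multi-index notation and write $du/u=\prod du_i/u_i$.

\begin{lemma}\label{charts}
There is a finite family of maps $\Theta:(0,1)^N\to H$, each with exponents $\alpha\in\Z_{\ge0}^N$, $\kappa\in\Z^N$ and continuous functions $J:[0,1]^N\to[0,\infty)$, $M:[0,1]^N\to\Mat_n(\R)\smallsetminus\{0\}$, such that:
\begin{itemize}
\item[(a)] $J>0$ on $[0,1)^N$, and for Borel $f\ge0$,
$$\int_Hf(h^{-1})\,d\lambda(h)=\sum_\Theta\int f(\Theta(u))J(u)u^{-\kappa}\,\frac{du}u.$$
\item[(b)] $\Psi(\Theta(u)^{-1})=u^{-\alpha}M(u)$, and $\kappa_i<0$ whenever $\alpha_i=0$.
\item[(c)] Each entry of $\Theta$ is a Laurent monomial times a function holomorphic near the closed unit polydisc. For $H$-invariant $W$ the same is true of $\chi_W\circ\Theta$, and the holomorphic factor has no zeros.
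\item[(d)] $\Theta(u)=\Theta_0(u')\,\omega(u'')$ for a splitting $u=(u',u'')$, where $\omega$ has Zariski dense image in $H$ and $\alpha_i=0$ for the coordinates of $u''$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $H$ with the graph of $\Psi|_H$, and let $\mathbf H$ be its Zariski closure. The left side of (a) is a right Haar integral, so it is given by an invariant algebraic volume form on $\mathbf H$. By Hironaka's theorem \cite{Hi}, $\mathbf H$ has a smooth projective compactification $\mathbf X$ over $\R$, with simple normal crossing boundary, such that $h\mapsto[\Psi(h^{-1}):1]$ extends to a morphism from $\mathbf X$ to projective space.

Near each real point of $\mathbf X$ choose real analytic coordinates $u$ in which the boundary is a union of coordinate hyperplanes. After rescaling, this description is valid near the closed complex unit polydisc. There every regular function on $\mathbf H$ is a Laurent monomial times a holomorphic function. The holomorphic factor is a unit if the regular function has no zeros on $\mathbf H$. This gives (c). Similarly, the volume form is a unit times $u^{-\kappa}du/u$, with $\kappa_i=-1$ when $\{u_i=0\}$ is not part of the boundary. The morphism has the form $[M(u):u^\alpha]$, where $M$ and $u^\alpha$ have no common zero.

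Cover the closure of $H$ in $\mathbf X(\R)$ by finitely many of the open unit cubes. Take a continuous partition of unity whose members are positive exactly on these cubes. Each open orthant of a cube is either contained in $H$ or disjoint from it. Keeping the former orthants and changing signs, we obtain maps $\Theta_0$ satisfying (a).

Since $D$ is proper and positive, it is bounded away from zero, so $M$ has no zeros on the closed orthant. If $\{u_i=0\}$ is part of the boundary, properness also forces $\alpha_i>0$. This gives (b).

Finally, let $Y_i$ be a basis of the Lie algebra of $H$, and put $\omega(u'')=\exp(\sum u''_iY_i)$ for $u''\in(0,1)^{\dim H}$. By right invariance, (a) remains true if we replace $\Theta_0$ by $\Theta_0\omega$ and integrate over $u''$. Properties (b) and (c) persist, with $\alpha_i=0$ and $\kappa_i=-1$ for the new coordinates.
\end{proof}

\begin{lemma}\label{growth}
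One of the following holds.
\begin{itemize}
\item[(i)] $\lambda(H_T)\gg T^\delta$ for some $\delta>0$.
\item[(ii)] $H$ is not tame, and $\lambda(H_T)\sim C(\log T)^r$, where $C,r>0$ do not depend on the norm.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $\mathbf H(\R)$ has a nontrivial unipotent element. Then $H$ contains a closed one-parameter group $u(t)$ on which $D$ grows polynomially. For a small neighborhood $\mathcal U$ of the identity, the sets $u(i)\mathcal U$, $i\in\Z$, are disjoint and have equal measure. This gives (i).

Otherwise $H=K\times A$, where $K$ is compact and $A\cong\R^r$ is diagonalizable in both $\R^d$ and $\R^n$. Then $\log D(k\exp Y)=\max_\beta\beta(Y)+O(1)$, where $\beta$ runs over the weights of $\Psi$. By properness, $\{Y:\max_\beta\beta(Y)\le1\}$ is a compact neighborhood of $0$. This gives the volume asymptotics. It also shows that \eqref{tame} fails when $W$ is a weight space of $A$ in $\R^d$ with nonzero weight.
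\end{proof}

Assume that case (i) holds. Let $a$ be the maximum of $\kappa_i/\alpha_i$ over all charts $\Theta$ and all $i$ with $\alpha_i>0$. Then $a>0$, since otherwise Lemma \ref{charts} would give $\lambda(H_T)\ll(\log T)^N$. For each chart put $I=\{i:\kappa_i=a\alpha_i\}$ and $r=|I|$. Let $b+1$ be the largest value of $r$, and call a chart \emph{leading} if $r=b+1$. Put $\Lambda(T)=T^a(\log T)^b$.

Write $u=(y,z)$, where $y=(u_i)_{i\in I}$ and $z\in Z=(0,1)^{N-r}$. The coordinates $u''$ are among those of $z$. The measure $z^{a\alpha-\kappa}dz/z$ is finite, because $a\alpha_i>\kappa_i$ for $i\notin I$. When $r\ge1$, we substitute $y_i=t^{-w_i}$, where $t>1$ and $w$ lies in the simplex
$$
\Sigma=\Big\{w\in(0,\infty)^I:\sum_{i\in I}\alpha_iw_i=1\Big\}.
$$
Then $y^{-\alpha}=t$ and
$$
y^{-\kappa}\,\frac{dy}y=t^{a-1}(\log t)^{r-1}\,dt\,dw,
$$
where $dw$ is a multiple of Lebesgue measure on $\Sigma$ (a point mass if $r=1$).

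On the disjoint union of the sets $\Sigma\times Z$ over the leading charts, define the finite measure
$$
d\sigma(w,z)=\frac1a\,J(0,z)\,z^{a\alpha-\kappa}\,\frac{dz}z\,dw.
$$
It has a positive density. For each leading chart fix a Borel map $\epsilon:\Sigma\to(0,\infty)^{N-r}$, to be specified in \S\ref{hulls}. For large $t$ put
$$
c_{w,z}(t)=\Theta\big(t^{-w},\,z+t^{-\epsilon(w)}\big),
$$
where $t^{-\epsilon}$ is the vector with entries $t^{-\epsilon_i}$. Each of these curves is definable, by Lemma \ref{charts}(c).

\begin{prop}\label{sweep}
Let $f$ be a bounded Borel function on $H$. Suppose that for $\sigma$-almost every $(w,z)$ the limit
$$
f^*(w,z)=\lim_{T\to\infty}\frac1T\int^Tf(c_{w,z}(t))\,dt
$$
exists. Then, for every norm,
$$
\frac1{\Lambda(T)}\int_{H_T}f(h^{-1})\,d\lambda(h)\longrightarrow\int\frac{f^*(w,z)}{\|M(0,z)\|^a}\,d\sigma(w,z).
$$
\end{prop}

The hypothesis holds when $f$ is the indicator function of a semialgebraic set. Indeed, by o-minimality each curve is eventually inside or eventually outside such a set.

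\begin{proof}
On a chart with $r=0$, the ball is contained in a set $\{Tz^\alpha>C^{-1}\}$. The contribution of this chart is $o(T^a)$, by dominated convergence with respect to $z^{a\alpha-\kappa}dz/z$.

A chart with $r\ge1$ contributes $\int_\Sigma\int_ZE_T(w,z)\,\frac{dz}z\,dw$, where
$$
E_T(w,z)=z^{-\kappa}\int_1^\infty f(\Theta)\,J\,\mathbf 1_{\{t\|M\|<Tz^\alpha\}}\,t^{a-1}(\log t)^{r-1}\,dt
$$
and $\Theta$, $J$, $M$ are evaluated at $(t^{-w},z)$. Uniformly in $w$, $z$ and $T\ge2$,
$$
|E_T(w,z)|\ll T^a(\log T)^{r-1}z^{a\alpha-\kappa}.
$$
So only the leading charts matter. By the same bound, it suffices to fix $w$ and to prove the formula with a cutoff $\zeta\in C_c(Z)$ inserted in the integral over $z$.

Choose $t_0$ large in terms of $\zeta$ and $w$. The range $t<t_0$ contributes $O(1)$. For each $t\ge t_0$ make the translation $z\mapsto z+t^{-\epsilon(w)}$ in the integral over $z$, and then integrate in $t$ first. The variable $z$ stays in a compact subset of $Z$, and the inner integral becomes
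\begin{equation}\label{inner}
\int_{t_0}^\infty f(c_{w,z}(t))\,A(t)\,\mathbf 1_{\{tB(t)<T\}}\,t^{a-1}(\log t)^b\,dt,
\end{equation}
where, as $t\to\infty$,
$$
A(t)\to A_\infty=\frac{\zeta(z)J(0,z)z^{-\kappa}}{\prod_iz_i},\qquad B(t)\to B_\infty=z^{-\alpha}\|M(0,z)\|.
$$
Since $a>0$, integration by parts gives
$$
\int_{t_0}^Sf(c_{w,z}(t))\,t^{a-1}(\log t)^b\,dt=\Big(\frac{f^*(w,z)}a+o(1)\Big)\Lambda(S).
$$
Hence \eqref{inner}, divided by $\Lambda(T)$, tends to $A_\infty B_\infty^{-a}f^*(w,z)/a$. It is also bounded uniformly in $z$. Integrating over $z$ completes the proof.
\end{proof}

Take $f=1$, and put $a=0$ in case (ii) of Lemma \ref{growth}. In both cases we find that
\begin{equation}\label{regular}
\lambda(H_{RT})\sim R^a\lambda(H_T)\qquad(R>0),
\end{equation}
and that the ratio of the volumes of the balls for two norms has a positive finite limit. It follows from \eqref{regular} that tameness does not depend on the norm.

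\section{Non-contraction and hulls}\label{hulls}
In this section we prove Theorem \ref{averages} and Proposition \ref{dominant}. Suppose $H$ is tame, so that case (i) of Lemma \ref{growth} holds. Fix a leading chart. We consider only those $w\in\Sigma$ whose entries are linearly independent over $\Q$; these form a set of full measure.

Let $V$ be a rational representation of $\SL(d,\R)$. By Lemma \ref{charts}(c), for $v\in V$,
\begin{equation}\label{expansion}
\Theta(t^{-w},z)v=\sum_\beta t^{-\beta\cdot w}C_\beta(z)v,
\end{equation}
where $\beta$ runs over a translate of $\Z_{\ge0}^I$ containing $0$. The $C_\beta$ are analytic on $Z$, and the convergence is absolute and locally uniform in $z$. The exponents $-\beta\cdot w$ are distinct, and only finitely many exceed a given number. Put
$$
\deg_zv=\max\{-\beta\cdot w:C_\beta(z)v\ne0\},\qquad\deg v=\max_{z\in Z}\deg_zv,
$$
with $\deg0=-\infty$. By analyticity, $\deg_zv=\deg v$ for almost every $z$. Let $V(w)=\{v:\deg v\le0\}$.

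\begin{lemma}\label{invariance}
For each $s\in\R$, the set $\{v:\deg v\le s\}$ is an $H$-invariant subspace. As $w$ varies, $V(w)$ takes finitely many values, each on a Borel set.
\end{lemma}

\begin{proof}
Write $z=(z',u'')$ as in Lemma \ref{charts}(d). Then $\deg v\le s$ means that $\|\Theta_0(t^{-w},z')v'\|=O(t^s)$ for each $z'$ and each $v'=\omega(u'')v$. These vectors $v'$ span the same space as $Hv$. This proves the first claim.

Let $K_\beta$ be the common kernel of all $C_{\beta'}(z)$ with $z\in Z$ and $\beta'\le\beta$ coordinatewise. Since $w$ is positive, $V(w)=\bigcap_{\beta\cdot w<0}K_\beta$. For each $i$, the set $\{\beta:\dim K_\beta\le i\}$ has finitely many minimal elements, by Dickson's lemma. Let $\mathcal B$ be the finite set of all these elements. For every $\beta$ there is $\beta'\in\mathcal B$ with $\beta'\le\beta$ and $K_{\beta'}=K_\beta$. So the intersection may be restricted to $\beta\in\mathcal B$.
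\end{proof}

For a fixed $z$, the curve $\Theta(t^{-w},z)$ can contract vectors of positive degree. The term $t^{-\epsilon}$ is there to prevent this.

\begin{lemma}\label{drift}
Given $V$, one can choose $\epsilon$ so that for each $w$, almost every $z$ has the following property. For all $v\in V$,
$$
\|c_{w,z}(t)v\|\to\infty\ \text{ if }\deg v>0,\qquad c_{w,z}(t)v\to C_0(z)v\ \text{ if }\deg v\le0.
$$
\end{lemma}

\begin{proof}
The second assertion is immediate from \eqref{expansion}. For the first, let $\mathcal A$ be the finite-dimensional space spanned by the entries of the $C_\beta$ with $\beta\cdot w<0$. Fix a point of $Z$. There is an integer $n_0$ such that no nonzero member of $\mathcal A$ vanishes at this point to order greater than $n_0$. This is a rank condition on an analytic matrix, so it holds at almost every $z$.

Let $\delta$ be the smallest gap between the numbers $0$ and $\beta\cdot w<0$ (take $\delta=1$ if there are no such $\beta$). Fix $\epsilon^0\in(0,1)^{N-r}$ with rationally independent entries, and put $\epsilon(w)=\delta\epsilon^0/(n_0+1)$. This is Borel in $w$, because $n_0$ depends only on the finite set $\{\beta:\beta\cdot w<0\}$.

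Let $z$ be as above and let $A\in\mathcal A$ be nonzero. In the Taylor expansion of $A(z+t^{-\epsilon})$, distinct monomials give distinct powers of $t$. Some monomial of degree at most $n_0$ occurs, so $t^\delta|A(z+t^{-\epsilon})|\to\infty$. Now suppose $\deg v=s=-\beta\cdot w>0$. Then $s\ge\delta$ and
$$
c_{w,z}(t)v=t^sC_\beta(z+t^{-\epsilon})v+O(t^{s-\delta}).
$$
Some coordinate of $C_\beta(\cdot)v$ is a nonzero member of $\mathcal A$, and the assertion follows.
\end{proof}

Write $\deg W$ and $\deg_zW$ for the degrees of $p_W$. The next lemma, whose proof is a variant of the Harder--Narasimhan argument, is where tameness is used.

\begin{lemma}\label{semistable}
For every subspace $W\subset\R^d$ we have $\deg W\ge0$. If $\deg W=0$, then $\deg_zW=0$ for every $z\in Z$.
\end{lemma}

\begin{proof}
First let $W$ be $H$-invariant. By Lemma \ref{charts}(c) there is a fixed $\beta$ such that $\deg_zW=-\beta\cdot w$ for all $z$. If this number is negative, then $\chi_W(c_{w',z}(t))\to0$ for all $z$ and all $w'$ near $w$. Apply Proposition \ref{sweep} to the indicator function of $\{\chi_W<1/R\}$. It shows that the upper limit in \eqref{tame} has a positive lower bound independent of $R$, a contradiction. So the lemma holds for invariant $W$.

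Decomposable vectors satisfy $\|p\|\,\|p\wedge p'\wedge p''\|\le\|p\wedge p'\|\,\|p\wedge p''\|$ in the Euclidean norm (cf.\ \cite[Lemma 5.6]{EMM}). Therefore
\begin{equation}\label{submodular}
\deg_z(W\cap W')+\deg_z(W+W')\le\deg_zW+\deg_zW'.
\end{equation}
Taking $z$ generic for the four subspaces gives the same inequality for $\deg$.

By Lemma \ref{invariance}, $\deg$ is $H$-invariant and takes finitely many values. Let $\mathcal L$ be the set of subspaces of minimal degree. It is stable under $H$, and by \eqref{submodular} it is stable under sums and intersections. Its smallest member is therefore invariant, and so has non-negative degree. Since $\deg\R^d=0$, we conclude that the minimal degree is $0$.

Now fix $z$, and suppose that $W\in\mathcal L$ is maximal subject to $\deg_zW<0$. The subspace $W_0=\bigcap_{h\in H}hW$ is a proper invariant member of $\mathcal L$, so $\deg_zW_0=0$. Let $W_1$ be minimal among the members of $\mathcal L$ strictly containing $W_0$. Its $H$-translates are also minimal, and they cannot all lie in $W$. So we may assume $W_1\not\subset W$, and then $W\cap W_1=W_0$. Since $\deg_zW_1\le0$, inequality \eqref{submodular} gives $\deg_z(W+W_1)<0$. This contradicts the maximality of $W$.
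\end{proof}

\begin{proof}[Proof of Theorem \ref{averages}]
In each leading chart, choose $\epsilon$ by Lemma \ref{drift} for $V=V_0\oplus\bigwedge\R^d$. By Lemmas \ref{drift} and \ref{semistable}, for almost every $(w,z)$ each curve $c_{w,z}(t)p_W$ tends either to infinity or to a nonzero vector. Hence Theorem \ref{bsx} applies to $c_{w,z}$.

Let $F$ be its hull. By Theorem \ref{bsx}(b) and Lemma \ref{drift}, the space of $F$-fixed vectors in $V_0$ is $V_0(w)$. By Lemma \ref{chevalley}, $F$ is then the identity component of the pointwise stabilizer of $V_0(w)$. Lemma \ref{invariance} shows that $F$ is normalized by $H$ and that only finitely many groups occur. Let $F_1,\dots,F_k$ be those which occur on a set of positive $\sigma$-measure. They are nontrivial, because the curves are unbounded.

The group $HF$ is the identity component of a real algebraic group, so it is closed. Thus $c_{w,z}(t)F\to h(w,z)F$ for some $h(w,z)\in H$, which we may choose to be a Borel function of $(w,z)$. Let $\sigma_j$ be the image under
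$$(w,z)\mapsto\big(h(w,z),M(0,z)\big)$$
of the restriction of $\sigma$ to the set where the hull is $F_j$. Proposition \ref{sweep} with $f=1$ gives \eqref{volume}. With $f(h)=\psi(hq)$, together with Theorem \ref{bsx}(c), it gives \eqref{Hlimit}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dominant}]
Let $C_R$ be the set of elements of $H$ whose entries are at most $R$ in absolute value. It suffices to take $C=C_R^{-1}$ and let $R\to\infty$. We have $h\in FC$ if and only if $h^{-1}\in C_RF$, and $C_RF$ is semialgebraic.

Let $c=c_{w,z}$ have hull $F_j$. If $F_j\subset F$, then $c(t)F$ converges in $HF/F\cong H/(H\cap F)$. So for large $R$, the curve eventually lies in $C_RF$. Conversely, suppose it eventually lies in some $C_RF$, and let $v\in V_0$ be the vector attached to $F$ by Lemma \ref{chevalley}. Then $c(t)v$ is bounded, so $F_j$ fixes $v$ and $F_j\subset F$. The result follows from Proposition \ref{sweep} and monotone convergence.
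\end{proof}

\section{Duality}
The following comparison is a form of the duality argument in \cite[\S4]{GW}. It does not require tameness.

\begin{lemma}\label{sandwich}
For $\delta>0$ there is a neighborhood $\mathcal U$ of the identity in $G$ with the following property. Let $g,g_*\in G$ and $g_0\in g_*\mathcal U$, and let $f\ge0$ in $C_c(G)$ be supported in $g\,\mathcal U$. Then $S_{f^H,\tau(g_0)}(T)$ lies between the two integrals
$$
\int_{H_{(1+\delta)^{\pm1}T}[g_*^{-1},g]}f^\Gamma(h^{-1}\pi(g_0))\,d\lambda(h).
$$
\end{lemma}

\begin{proof}
Choose $\mathcal U$ so that for $u,u'\in\mathcal U$, the map $A\mapsto\Psi(u)^{-1}A\Psi(u')$ changes norms by a factor of at most $1+\delta$ in either direction. We have
$$
S_{f^H,\tau(g_0)}(T)=\int_H\sum_{\gamma\in\Gamma_T}f(h^{-1}g_0\gamma)\,d\lambda(h).
$$
If $f(h^{-1}g_0\gamma)\ne0$, then $\gamma=u^{-1}(g_*^{-1}hg)u'$ with $u,u'\in\mathcal U$. So $D(\gamma)$ and $D(g_*^{-1}hg)$ agree up to a factor of $1+\delta$.
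\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
We may assume $f\ge0$. Write $f$ as a finite sum of functions $f_i\ge0$ supported in sets $g_i\,\mathcal U$. Apply Lemma \ref{sandwich} to each $f_i$ with $g_*=g_0$, and then apply \eqref{Hlimit} to the resulting skew balls. Up to a factor of $(1+\delta)^a$, all limit points of $S_{\varphi,x}(T)/\Lambda(T)$ are equal to
$$
\sum_{i,j}\int\frac{(h\,\widetilde m_{F_j,q})(f_i)}{\|\Psi(g_0)^{-1}M\Psi(g_i)\|^a}\,d\sigma_j(h,M).
$$
Up to another such factor, this is the right side of \eqref{Slimit}. Now let $\delta\to0$.

By Fubini's theorem and the invariance of $m$,
$$
\widetilde S_{\varphi,x}(T)=\int_Gf(g)\,\lambda(H_T[g_0^{-1},g])\,dm(g).
$$
The last assertion follows from \eqref{volume} by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Theorem \ref{formula} and \eqref{volume}, the limit exists for every $\varphi$. It is a positive linear functional, so it defines a Radon measure $\mu_x$. Clearly $\supp\mu_x\subset\overline{x\Gamma}$.

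Suppose $\varphi\ge0$ and $\varphi(x\gamma)>0$. Let $h_0$ be in the support of the projection of $\sigma_1$ to $H$. Choose $f\ge0$ with $f(h_0g_0\gamma)>0$ and $f^H\le\varphi$. Since $hg_0\gamma$ lies in the support of $h\,\widetilde m_{F_1,q}$, the inner integral in \eqref{Slimit} is positive for $j=1$ and $h$ near $h_0$. Hence $\mu_x(\varphi)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
Under the hypothesis of (i), each $h\,\widetilde m_{F_j,q}$ equals $m$. The two limits in Theorem \ref{formula} then coincide, and they are positive.

For (ii), write $\overline{F_jq}=L_jq$. The set $HL_j$ is an orbit of $H\times L_j$ in $G$, so it is either open or null. Suppose it is open. Since $H$ normalizes $F_j$, we have $g^{-1}F_jg\subset L_j$ for all $g\in HL_j$, and hence for all $g\in G$ by analyticity. Thus $L_j$ contains a nontrivial connected normal subgroup of $G$. By irreducibility, $L_jq=G/\Gamma$.

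The right side of \eqref{Slimit} equals $\sum_j\mu_j(f)$, where each $\mu_j$ is a nonzero measure on $G$. If $F_jq$ is dense, then $\mu_j$ is absolutely continuous. If not, then $\mu_j$ is concentrated on the null set $HL_jg_0\Gamma$. Since $\mu_x(f^H)$ is a constant multiple of $\sum_j\mu_j(f)$, a Borel set is $\mu_x$-null exactly when its preimage in $G$ is null for every $\mu_j$. This proves the two equivalences. The converse of (i) follows, because every dominant subgroup contains some $F_j$ and the limit for $\widetilde S$ is absolutely continuous.
\end{proof}

\section{Groups which are not tame}
We now prove Theorem \ref{main}(ii). Let $G=\SL(d,\R)$ and $\Gamma=\SL(d,\Z)$, and view $G/\Gamma$ as the space of unimodular lattices. Suppose \eqref{tame} fails for $W$, and write $\chi=\chi_W$. Let
$$P=\{g\in G:gW=W,\ \det(g|_W)=1\},$$
with Lie algebra $\mathfrak p$. This group is normalized by $H$.

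For $s>0$, the lattices which meet $W$ in a lattice of covolume $s$ form a closed $P$-orbit. Let $\rho_s$ be its invariant probability measure. Then:
\begin{itemize}
\item $h^{-1}\rho_s=\rho_{s/\chi(h)}$ for $h\in H$.
\item As $s\to0$, the support of $\rho_s$ leaves every compact set, by Mahler's criterion.
\item As $s\to\infty$, we have $\rho_s\to m'$.
\end{itemize}
The last property is the equidistribution of expanding horospheres \cite[Prop.~2.2.1]{KM}. It applies because $\rho_1$ is invariant under the unipotent radical of $P$.

\begin{lemma}\label{joining}
Suppose $h_i\to\infty$ in $H$, $s_i\to\infty$ and $s_i/\chi(h_i)\to\infty$. Then for $\psi,\psi'\in C_c(G/\Gamma)$,
$$
\int\psi(q)\,\psi'(h_i^{-1}q)\,d\rho_{s_i}(q)\longrightarrow m'(\psi)\,m'(\psi').
$$
\end{lemma}

\begin{proof}
We first show that $h$ is bounded if $\Ad(h)^{\pm1}$ are bounded on $\mathfrak p$. Suppose $d\ge3$, and write $h=\left(\begin{smallmatrix}A&B\\0&C\end{smallmatrix}\right)$ in a basis adapted to $W$. The action on the upper right block is $Y\mapsto AYC^{-1}$, so $\|A\|\|C^{-1}\|$ and $\|A^{-1}\|\|C\|$ are bounded. Since $\det h=1$, it follows that $A^{\pm1}$ and $C^{\pm1}$ are bounded. The upper right block of $\Ad(h)\operatorname{diag}(Y_1,Y_2)$ is $(BY_2-AY_1A^{-1}B)C^{-1}$. Here $Y_1$ and $Y_2$ are arbitrary traceless matrices, and one of them has size at least two. So $B$ is bounded.

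If $d=2$, then $H$ is conjugate to the identity component of the diagonal group or of the triangular group. The latter is tame (\S\ref{parabolic}). For the former the claim is clear, since $H$ acts on $\mathfrak p$ by $\chi^2$.

Let $\nu_i$ be the image of $\rho_{s_i}$ under $q\mapsto(q,h_i^{-1}q)$. Both marginals of $\nu_i$ tend to $m'$. Passing to a subsequence, we may assume that $\nu_i$ converges to a probability measure $\nu$ with marginals $m'$. We may also assume that the norm of $\Ad(h_i^{-1})$ on $\mathfrak p$ tends to infinity; the case of $\Ad(h_i)$ is symmetric.

Passing to a further subsequence, choose $Y_i\to0$ in $\mathfrak p$ with $\Ad(h_i^{-1})Y_i\to Y\ne0$. The eigenvalues of $Y_i$ tend to zero, so $Y$ is nilpotent. Since $\nu_i$ is invariant under $(p,h_i^{-1}ph_i)$ for $p\in P$, the limit $\nu$ is invariant under $(e,\exp tY)$. Thus for $\psi\ge0$, the second marginal of $\psi(q)\,d\nu(q,q')$ is invariant under $\exp tY$ and absolutely continuous. This flow is ergodic \cite{HM}, so the marginal is $m'(\psi)\,m'$. Hence $\nu=m'\otimes m'$.
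\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
The noncompact group $H$ acts ergodically on $G/\Gamma$. So $\Gamma$ has a dense orbit in $\HG$, and the points with dense orbit form a residual set. It remains to show that the set $E$ of points $x$ at which $S_{\varphi,x}(T)/\lambda(H_T)$ converges is meager.

Suppose not. Choose a bounded open set $Q\subset G$ such that $E\cap\tau(Q)$ is not meager. After rescaling $\varphi$, write $\varphi=f^H$ with $f\ge0$ and $m(f)=1$. Choose $R$ so that for all $g_*\in Q$ and $g\in\supp f$,
$$
H_{T/R}\subset H_T[g_*^{-1},g],\qquad H_{2T}[g_*^{-1},g]\subset H_{RT}.
$$
By \eqref{regular} and the failure of \eqref{tame}, there are $\eta>0$ and $T_l\to\infty$ such that
\begin{equation}\label{escape}
\lambda(\{h\in H_{T_l/R}:\chi(h)>l\})\ge\eta\,\lambda(H_{T_l}).
\end{equation}
Passing to a subsequence, we may assume that the images under $\chi$ of the measures $\lambda|_{H_{RT_l}}/\lambda(H_{T_l})$ converge to a finite measure $\theta$ on $[0,\infty]$.

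Fix $\delta\in(0,1)$, and let $\mathcal U$ be as in Lemma \ref{sandwich}. For fixed $T$, the sum $S_{\varphi,x}(T)$ is continuous in $x$. So the condition
\begin{equation}\label{baire}
\left|\frac{S_{\varphi,x}(T)}{\lambda(H_T)}-\ell\right|\le\delta\quad\text{for all }T\ge T_0
\end{equation}
defines a closed set. As $\ell$ and $T_0$ run over $\Q$, these sets cover $E$. Hence, for some $\ell$ and $T_0$, \eqref{baire} holds on $\tau(O)$ for a nonempty open set $O\subset Q$. Shrinking $O$, we may assume that $\pi$ is injective on $O$ and that $O\subset g_*\mathcal U$ with $g_*\in Q$. Take $\psi\ge0$ in $C_c(\pi(O))$ with $m'(\psi)=1$.

Write $f$ as a finite sum of nonzero functions $f_i\ge0$ supported in sets $g_i\,\mathcal U$, with $g_i\in\supp f$. Put
$$
\ell_*=\sum_im(f_i)\lim_{T\to\infty}\frac{\lambda(H_T[g_*^{-1},g_i])}{\lambda(H_T)}\le R^a.
$$
Integrate the lower bound of Lemma \ref{sandwich} over $\pi(g_0)\in\pi(O)$ against $\psi\,dm'$. By the Howe--Moore theorem \cite{HM},
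$$\int\psi(q)f_i^\Gamma(h^{-1}q)\,dm'(q)\to m(f_i)\quad\text{as }h\to\infty.$$
Using \eqref{regular} and \eqref{baire}, we obtain
\begin{equation}\label{lower}
\ell+\delta\ge(1+\delta)^{-a}\ell_*.
\end{equation}

Next integrate the upper bound of Lemma \ref{sandwich} against $\psi\,d\rho_s$, at time $T_l$. The functions to be integrated over the skew balls are now
$$
\Phi_i(s,h)=\int\psi(q)f_i^\Gamma(h^{-1}q)\,d\rho_s(q).
$$
They are bounded uniformly in $s$ and $h$. There is $s_1>0$ such that they vanish when $s/\chi(h)<s_1$. In particular, for fixed $s$ and large $l$, they vanish on the set in \eqref{escape}, which lies in each of the skew balls.

By Lemma \ref{joining} there are $s_2>s_1$ and a compact set $C\subset H$ such that $\Phi_i(s,h)\le(1+\delta)m(f_i)$ whenever $s\ge s_2$, $s/\chi(h)\ge s_2$ and $h\notin C$. The set $C$ is negligible, since $\lambda(H_T)\to\infty$. The remaining $h$ satisfy $\chi(h)\in[s/s_2,s/s_1]$. After division by $\lambda(H_{T_l})$, their contribution has upper limit $O(\theta([s/s_2,s/s_1]))$, which tends to $0$ as $s\to\infty$.

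Let $l\to\infty$ and then $s\to\infty$. Since $\rho_s(\psi)\to1$, we get
\begin{equation}\label{upper}
\ell-\delta\le(1+\delta)\big((1+\delta)^a\ell_*-\eta\big).
\end{equation}
Neither $\eta$ nor $R$ depends on $\delta$, and $\ell_*\le R^a$. So \eqref{lower} and \eqref{upper} are incompatible for small $\delta$.
\end{proof}

\section{Examples}
\subsection{Groups without real characters}\label{nochar}
Suppose $H$ is generated by unipotent and compact subgroups. Then every $\chi_W$ is trivial, so $H$ is tame. This proves Corollary \ref{app1}(a).

The largest u-subgroup $H_u$ of $H$ is normal and cocompact. Proposition \ref{dominant} with $\mathcal F=\{H_u\}$ shows that all $F_j$ lie in $H_u$. So in Corollary \ref{criterion}(i) it suffices to test normal subgroups of $H$. If $H$ is semisimple and balanced, no proper normal subgroup is dominant. Then $k=1$ and $F_1=H$, and we recover the matrix norm case of \cite[Cor.~2.12]{GW} for connected linear $G$.

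\subsection{Parabolic subgroups}\label{parabolic}
Let $G$ be semisimple and let $H$ be the identity component of a parabolic subgroup. Then $G=HK$ with $K$ a compact subgroup, and $m$ is proportional to the image of $\lambda\times dk$. For $g=hk$ and $H$-invariant $W$, we have $D(g)\asymp D(h)$ and $\|g^{-1}p_W\|\asymp\chi_W(h)^{-1}$.

The group $G$ is itself tame, so \S\S\ref{curves}--\ref{hulls} apply to $G$ in place of $H$. Along almost every curve $c_{w,z}$ in $G$, the vector $c_{w,z}(t)p_W$ stays away from $0$. By Proposition \ref{sweep}, the limiting proportion of $g\in G_T$ with $\|g^{-1}p_W\|<1/R$ tends to zero as $R\to\infty$. Together with \eqref{regular}, this gives \eqref{tame} for $H$ and proves Corollary \ref{app1}(b).

\subsection{A limit of mixed type}
We prove Corollary \ref{app2}. Consider on $\R^4$ the cubic
$$
\Pi(v)=v_4(v_1^2+v_2^2+v_3^2-v_4^2).
$$
Together with its partial derivatives of all orders, it spans a space of dimension $10$. The group $H=\R^4$ acts on this space by translations. This embeds $H$ as a unipotent subgroup of $G=\SL(10,\R)$, and the matrix entries span the same space of polynomials. The first derivatives of $\Pi$ have no common real zero other than $0$. Therefore
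$$
D(v)\asymp1+|v|^2+|\Pi(v)|.
$$
For the same reason, the zeros of $\Pi$ on the unit sphere are simple. So
$$
\lambda(H_T)\asymp\int_0^{\sqrt T}\min(1,T/r^3)\,r^3\,dr\asymp T^{3/2}.
$$

The zero set of $\Pi$ is the union of the hyperplane $F=\{v_4=0\}$ and a quadratic cone. For either of these, consider the points within distance $1$ of it which satisfy $\delta\sqrt T\le|v|\le2\delta\sqrt T$. For a small fixed $\delta$, they form a subset of $H_T$ of volume $\asymp T^{3/2}$.

The first subset shows that $F$ is dominant, so $F$ contains some $F_j$. The second meets a bounded neighborhood of any fixed hyperplane in volume $o(T^{3/2})$. By Proposition \ref{dominant} with $\mathcal F=\{F_1,\dots,F_k\}$, the $F_j$ cannot all be proper subspaces. So one of them is $H$. By Corollary \ref{criterion}(ii), it remains to find $g_0$ such that $H\pi(g_0)$ is dense and $F\pi(g_0)$ is not.

Take the polynomial $v_4$ as the first basis vector, and let $L\cong\SL(9,\R)\ltimes\R^9$ be its stabilizer in $G$. Then $F\subset L$ and $L\pi(e)$ is closed. So $F\pi(g_0)$ is not dense for any $g_0\in L$.

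Suppose that $H\pi(g_0)$ is not dense for any $g_0\in L$. By Ratner's theorem and \cite[Prop.~3.2]{S}, each $g_0^{-1}Hg_0$ then lies in a proper $\Q$-subgroup of $G$. There are countably many such subgroups, so by Baire's theorem and analyticity, one of them contains all of these conjugates. Hence the $L$-module $\mathfrak s\subset\mathfrak{sl}_{10}$ generated by the Lie algebra of $H$ is proper.

Under $\SL(9,\R)$ we have
$$\mathfrak{sl}_{10}=\mathfrak u^-\oplus\mathfrak{sl}_9\oplus\R\oplus\mathfrak u,$$
where $\mathfrak u$ is the Lie algebra of the unipotent radical of $L$. The four summands are irreducible and pairwise non-isomorphic. Since $H$ does not preserve the line $\R v_4$, the module $\mathfrak s$ contains $\mathfrak u^-$. Bracketing twice with $\mathfrak u$ gives the other three summands. This contradiction completes the proof.

\end{document}
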